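\documentclass[11pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cM{{\mathcal M}}
\def\cJ{{\mathcal J}}
\def\cK{{\mathcal K}}
\def\cN{{\mathcal N}}
\def\e{\varepsilon}
\def\ga{\gamma}
\def\de{\delta}
\def\De{\Delta}
\def\la{\lambda}
\def\vt{\vartheta}
\def\ls{\lesssim}
\def\gs{\gtrsim}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\rot{rot}
\DeclareMathOperator\dist{dist}

\title[H\"older density of elliptic geodesics]
{For $\alpha<3/5$, $C^{2,\alpha}$ densely the 2-sphere\\ has an elliptic closed geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $\alpha<3/5$, a smooth riemannian metric on the 2-sphere or the projective plane is a $C^{2,\alpha}$ limit of smooth metrics with an elliptic closed geodesic. The same holds on any closed surface, unless the geodesic flow is Anosov.
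\end{abstract}

\maketitle

A closed geodesic on a surface is \emph{elliptic} if the eigenvalues of its linearized Poincar\'e map are not real. Poincar\'e~\cite{Po} expected every convex surface to have a simple closed geodesic which is elliptic or degenerate, and Grjuntal showed that this is false (see~\cite{CO}). Allowing self-intersections, and answering a conjecture of Herman, Contreras and Oliveira~\cite{CO} proved that the metrics with an elliptic closed geodesic are $C^2$ dense on the 2-sphere and the projective plane. Contreras and Mazzucchelli~\cite{CM} extended this to all closed surfaces: a $C^2$ generic metric has an elliptic closed geodesic or an Anosov geodesic flow.

We obtain density in a finer topology.

\medskip
\noindent{\bf Theorem A.}
{\it Let $0<\alpha<3/5$. Every $C^\infty$ metric on a closed connected surface whose geodesic flow is not Anosov is a $C^{2,\alpha}$ limit of $C^\infty$ metrics with an elliptic closed geodesic.}
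\medskip

The sphere, the projective plane, the torus and the Klein bottle have no Anosov geodesic flows~\cite{Kl}, so on them the theorem applies to every smooth metric. For smaller exponents the proof also locates the geodesic.

\medskip
\noindent{\bf Theorem B.}
{\it If $\alpha<1/2$, the elliptic closed geodesic in theorem~A can be taken tangent to any prescribed non-empty open set of directions.}
\medskip

The model for these results is Newhouse's theorem~\cite{Ne} on $C^2$ generic hamiltonians. The proofs in~\cite{CO,CM} have two parts. First, if all closed geodesics are robustly hyperbolic, then they are uniformly hyperbolic. Second, uniform hyperbolicity of the closed geodesics makes a Kupka-Smale geodesic flow Anosov. We use the second part as it stands in~\cite{CM}. The first part rests on Ma\~n\'e's theory and on a Franks' lemma for geodesic flows~\cite{CP}, whose perturbations are supported in tubes of uncontrolled width and are small only in the $C^2$ norm. This is the part that we replace. The recent $C^\infty$ closing lemma of Liu and Ures~\cite{LU} does not determine the type of the closed geodesics it produces; we need it only for theorem~B.

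As explained in~\cite{CO}, a $C^\infty$ small perturbation of an elliptic closed geodesic rules out both ergodicity and structural stability. Hence a smooth metric on a closed surface whose geodesic flow is $C^{2,\alpha}$ structurally stable, with $\alpha<3/5$, is Anosov. One would like to have theorem~A in the $C^\infty$ topology. We do not prove this, nor the $C^3$ case, and we do not claim that $3/5$ is optimal.

\medskip
Here is an outline. To a hyperbolic closed geodesic $\ga$ we attach a number $\cM$, such that a bound on $\cM$ means uniform hyperbolicity. We cut $\ga$ into segments, on each of which some basis of Jacobi fields has cubic integral $O(\cM)$. Then we count the visits of these segments to balls of radius $D\ge1/\cM$ in the unit tangent bundle.
\begin{itemize}
\item In the \emph{sparse case} there are always $O(\sqrt D\,\cM)$ visits. We change the curvature, with a fixed sign, near two of the segments, and we let $\ga$ move. The perturbation follows the geodesic by means of a fixed point argument. If $\cM$ is large the rotation number changes, so the geodesic becomes elliptic on the way.
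\item In the \emph{crowded case} some ball has many more visits. Then part of $\ga$ is almost periodic, and averaging its periods gives a very accurate closed pseudo-orbit. An index argument in the plane lets us assume that its strands are well separated. We close it and make it elliptic.
\end{itemize}
With the trivial bound $O(\cM)$ for the number of visits, the first argument stops at $\alpha=1/2$. The second one is what allows us to pass this exponent.

In \S\ref{s1} we collect estimates for pseudo-orbits. The crowded case is treated in \S\ref{s2} and the sparse case in \S\ref{s3}. The theorems are proved in \S\ref{s4}.

\section{Pseudo-orbits of the geodesic flow.}\label{s1}

Scale the metric $g$ of the surface $M$ so that its injectivity radius exceeds $100$. Let $\phi_t$ be the geodesic flow on $SM$, $X$ its generator, $\iota v=-v$ the flip, and $K$ the curvature. We embed $SM$ in a euclidean space and use its norm.

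We write $f\ls f'$ for $f\le Cf'$, and $f\approx f'$ if also $f'\ls f$. The letter $c$ denotes small positive constants. All constants are uniform along a $C^\infty$ convergent sequence of metrics, whose unit tangent bundles we identify by rescaling.

\subsection{Frames and rotation numbers}
Along a curve $w$ in $SM$ consider the Jacobi equation $y''+K(w(t))y=0$, or
$$
Y'=LY,\qquad Y=(y,y'),\qquad L=\begin{pmatrix}0&1\\-K&0\end{pmatrix}.
$$
A \emph{frame} is a matrix solution $\Phi$ with determinant $1$. We write $A=\|\Phi\|=\|\Phi^{-1}\|\ge1$. Both $A$ and $|Y|$ change by a bounded factor in unit time. Moreover $\int_Ey^2\gs|Y(t)|^2$ if $E\subset[t,t+1]$ has measure at least $1/4$. By variation of constants, replacing $K$ by $K+k$ on an interval $I$ turns $\Phi$ into a frame
\begin{equation}\label{var}
\Phi\cdot\Big(\mathrm{Id}+O\big({\textstyle\int_I}|k|A^2\big)\Big),
\qquad {\textstyle\int_I}|k|A^2\le\|k\|_{L^3(I)}\|A\|_{L^3(I)}^2,
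\end{equation}
provided that the integral is bounded.

The \emph{rotation number} of a periodic traceless linear system in the plane is the mean clockwise angular speed of its solutions. It is continuous in the coefficients. For the Jacobi equation we denote it by $\rot(K)$; it is non-decreasing in $K$. If the monodromy is not elliptic, the mean angle per period is a multiple of $\pi$. Thus:
\begin{itemize}
\item[(R)] \emph{A connected family of systems with a common period and non-constant rotation number contains an elliptic one.}
\end{itemize}
For periodic $K$, or for a closed curve $w$, let
$$
\sigma=\inf\{\la>0\;|\;\rot(K-\la)<\rot(K+\la)\}.
$$
By monotonicity, $\sigma$ is $1$-Lipschitz in $K$ for the supremum norm.

\begin{lemma}\label{adapt}
Let $K$ have period $q\ge1$ and let $m\in\{2,3\}$.

{\rm(a)} There is a frame, called \emph{adapted}, such that $\|\Phi\xi\|_{L^m[0,2q]}\approx a|\xi|$ for all $\xi$, where $a=\|A\|_{L^m[0,2q]}$. Any other frame has $L^m[0,2q]$ norm $\gs a$. The matrix $P$ defined by $\Phi(t+q)=\Phi(t)P$ satisfies $\|P\|\ls1+|\tr P|$.

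{\rm(b)} If $m=2$ and the spectral radius of $P$ is at most $e^\ell$, where $0<\ell\le c$, then $\sigma\ls\ell/a^2$.
\end{lemma}

\begin{proof}
(a) Every norm on $\R^2$ is within a factor $2$ of a euclidean one. This gives $\Phi$. Any other frame is $\Phi Q$ with $\|Q\|\ge1$. The bound on $P$ follows from $P^2=(\tr P)P-\mathrm{Id}$.

(b) Adding a constant $\pm\la$ to $K$, with $\la a^2$ small, multiplies $P^2$ by a matrix which turns every direction by at least $c\la a^2$, in the sense given by the sign. Suppose that $\la<\sigma$, and let $R_\vt$ be the rotation by $\vt$. Then $P^2R_\vt$ has constant rotation number for $|\vt|<c\la a^2$, so it is never elliptic there. But
$$
|\tr P^2R_\vt+\tr P^2R_{-\vt}|=2\cos\vt\,|\tr P^2|\le4\cos\vt\cosh2\ell .
$$
Hence $\la a^2\ls\ell$.
\end{proof}

\subsection{Nearby pseudo-orbits}
A \emph{pseudo-orbit} is a Lipschitz curve $w$ in $SM$. Its \emph{error} is $e=\dot w-X(w)$. We write $\|e\|$ for the $L^{3/2}$ norm, taken over one period if $w$ is closed. By Gronwall's inequality, on intervals $I$ of length at least $1$ two pseudo-orbits satisfy
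\begin{equation}\label{sup}
\sup\nolimits_I|\tilde w-w|\ls\|\tilde w-w\|_{L^3(I)}+\|e\|+\|\tilde e\|.
\end{equation}

Choose small discs $y\mapsto E(v,y)$, $y\in\R^2$, centered at $v\in SM$ and depending smoothly on $v$, whose derivative at $0$ identifies Jacobi data with the contact plane. This requires a normal vector, which we choose continuously along each curve. On a one-sided closed curve, this only multiplies the monodromy by $-1$.

If $\tilde w$ is near $w$, write $\tilde w(t)=\phi_{\tau(t)}E(w(t),y(t))$. Since the linearized flow preserves the contact plane,
\begin{equation}\label{ode}
\begin{aligned}
y'&=f(t,y)+O(|\tilde e|),&\qquad \tau'&=O(|y|^2+|e|+|\tilde e|),\\
f(t,0)&=O(|e|),&\qquad \partial_yf&=L+O(|y|+|e|).
\end{aligned}
\end{equation}
The function $f$ depends only on $w$. True orbits solve $y'=f(t,y)$.

\begin{lemma}\label{near}
Let $w$ have a frame with $\|A\|_{L^3(I)}\le b$. Suppose that for some $t_0\in I$
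$$
|\tau(t_0)|+|\Phi(t_0)^{-1}y(t_0)|+b\|e\|+b\|\tilde e\|\le s\le c\,b^{-3}.
$$
Then $|\tau|+|\Phi^{-1}y|\ls s$ on $I$. Hence $|\tilde w-w|\ls sA$ and $\|\tilde w-w\|_{L^3(I)}\ls sb$.
\end{lemma}

\begin{proof}
As long as $|\tau|+|\Phi^{-1}y|\le Cs$, equation~\eqref{ode} bounds the variation of $\tau$ and of $\Phi^{-1}y$ by a constant times
$\int A(|y|^2+|e|+|\tilde e|)\le C^2s^2b^3+s$.
For $C$ large and $c$ small, the bound therefore persists on all of $I$.
\end{proof}

\subsection{Almost periods}
Let $w$ be closed, with period $q\ge1$ and $\|e\|$ small. The function
$$
\De(T)=\|w(\cdot+T)-w\|_{L^3[0,q]}
$$
is even and subadditive on $\R/q\Z$. Comparing $w(t+\tau)$ with $\phi_\tau w(t)$ gives
\begin{equation}\label{short}
\De(\tau)+\|e\|\approx|\tau|\,q^{1/3}+\|e\|\qquad\text{for }|\tau|\le10 .
\end{equation}
In particular $q>10$.

\begin{lemma}\label{group}
Let $\|e\|\le s\le c\,q^{-2/3}$.

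{\rm(a)} Suppose that $\De\le s$ on a set $S\ni0$ of $n$ points of $\R/q\Z$ with mutual distances at least $1$. Then there is an integer $j\in[n,q]$ such that $\De(kq/j)\ls js/n$ for all $k\in\Z$.

{\rm(b)} Suppose that $\De(T)\le s$ and $\dist(T,q\Z)\ge1$. Then there is $T'=T+O(s)$ of finite order $j\in[2,q]$ with $\De(T')\ls s$.

{\rm(c)} If $T'$ has order $j$ and $I$ is an interval of length $p=q/j$, then $\|w(\cdot+kp)-w\|_{L^3(I)}\le j^{2/3}\De(T')$ for all $k\in\Z$.
\end{lemma}

\begin{proof}
(a) By~\eqref{short}, two sums of at most $5q$ elements of $\pm S$ are at distance either less than $1/10$ or more than $10$. In the first case call them equivalent. There are at most $q/10$ classes. The set of classes of sums of at most $k$ elements grows strictly with $k$ until it stabilizes. So the classes form a group $G$, of some order $j\in[n,q]$.

In the Cayley graph of $G$ every ball of radius $1$ has at least $n$ vertices, so the diameter is at most $3j/n$. Hence each $u\in G$ has a representative $x_u$ with $\De(x_u)\le3js/n$. By~\eqref{short}, $x_u+x_v-x_{u+v}$ is congruent to a small real number $\tau(u,v)=O(q^{-1/3}js/n)$, and $\tau$ is a real cocycle. Averaging the cocycle identity shows that
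$$
u\mapsto x_u-\tfrac1j\textstyle\sum_v\tau(u,v)
$$
is a homomorphism $G\to\R/q\Z$. It is injective, so its image consists of the multiples of $q/j$. Now use~\eqref{short} again.

(b) By the pigeonhole principle, $iT\equiv\tau$ for some $1\le i\le q$ and $|\tau|\le1$. By~\eqref{short}, $|\tau|q^{1/3}\ls is$. Take $T'=T-\tau/i$.

(c) Write $kp\equiv lT'$ with $0\le l<j$. The intervals $I+iT'$, $0\le i<j$, tile the circle. Apply the triangle inequality and H\"older's inequality.
\end{proof}

\begin{lemma}\label{aver}
Let $q=jp$ with $p\ge1$. Suppose that $\De(kp)\le j^{1/3}d$ for all $k$, with $d$ small. Then there is a $p$-periodic pseudo-orbit $\bar w$, the \emph{average} of $w$, such that
$|w(t)-\bar w(t)|\le\frac2j\sum_{k=0}^{j-1}|w(t+kp)-w(t)|$ and
$$
\|\bar e\|\le\tfrac{11}{10}\Big\|\tfrac1j\textstyle\sum_ke(\cdot+kp)\Big\|_{L^{3/2}[0,p]}+Cd^2
\le\tfrac{11}{10}j^{-2/3}\|e\|+Cd^2 .
$$
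\end{lemma}

\begin{proof}
Let $w_k=w(\cdot+kp)$. Let $m$ be the mean of the $w_k$ and $V^2$ the mean of the $|w_k-w_l|^2$. Then $\|V\|_{L^3[0,p]}\le d$, and $V$ is uniformly small by~\eqref{sup}. Extend $X$, and the nearest point projection $\Pi$ onto $SM$, smoothly to the ambient space. By Taylor's formula $\Pi(m)=m+O(V^2)$, and the mean of the $X(w_k)$ is $X(m)+O(V^2)$. Since $\|D\Pi(m)\|\le\frac{11}{10}$, the curve $\bar w=\Pi(m)$ has the stated properties.
\end{proof}

\subsection{Crossings and fixed points}
For geodesic arcs $\beta,\beta'$ of length at most $2$, let $\angle(\beta,\beta')$ be the distance between their sets of unit tangent vectors, taken with both orientations.

\begin{lemma}\label{cross}
The set $\{t\;|\;\dist(\beta(t),\beta')\le r\}$ is covered by $O(1)$ intervals of length $O(r/\angle(\beta,\beta'))$.
\end{lemma}

\begin{proof}
We may assume that $r\le c\,\angle(\beta,\beta')$. Let $y$ be the signed distance from $\beta(t)$ to the prolongation of $\beta'$. At a time in the set, $|y'|\gs\angle(\beta,\beta')$. Since $|y''|\ls|y|+|y'|$, this persists on an interval of fixed length around that time.
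\end{proof}

The next lemma is a version with errors of a classical index argument for maps near the identity (cf.~\cite{Bo}).

\begin{lemma}\label{poly}
Let $G$ be a $C^1$ map from a round disc into $\R^2$ which preserves an area form, with $\|DG-\mathrm{Id}\|\le\frac1{100}$. Let $(z_i)$ be a periodic sequence in the disc with $|z_{i+1}-G(z_i)|<\frac1{100}|z_{i+1}-z_i|$. Then $G$ has a non-hyperbolic fixed point.
\end{lemma}

\begin{proof}
Along each oriented edge $[z_i,z_{i+1}]$, the field $V(z)=G(z)-z$ is non-zero and makes an angle less than $1/10$ with the edge. The closed polygon contains a simple closed one, whose exterior angles are less than $1/5$. By the theorem of turning tangents, $V$ has index $1$ along it. So $V$ has a zero at which $2-\tr DG=\det DV\ge0$. There $0<\tr DG\le2$.
\end{proof}

\section{Crowded geodesic segments.}\label{s2}

The \emph{number of visits} of a geodesic $\ga$ to a set during an interval $J$ is the largest number of times in $J$, with mutual distances at least $1$, at which $\dot\ga$ lies in the set. In this section $\alpha<3/5$, and we assume that \emph{all closed geodesics of $g$ are hyperbolic}.

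\begin{proposition}\label{crowded}
For every $\e_*>0$ there is $Z$ with the following property. Let $\ga$ be a geodesic with a frame such that $\int_JA^3\le\cM$, where $\cM\ge1$. Suppose that during $J$ it makes at least $Z\sqrt D\,\cM$ visits to a ball of radius $D\ge1/\cM$. Then $e^{2\psi}g$ has an elliptic closed geodesic for some $\psi\in C^\infty(M)$ with $\|\psi\|_{C^{2,\alpha}}<\e_*$.
\end{proposition}

We use two small constants $\e$ and $c_0\ll\e^2$, which are fixed in the proof of lemma~\ref{reduce}.

\begin{definition}
A \emph{$b$-loop} is a closed pseudo-orbit, of some period $q\ge1$, with $\|e\|\le\de:=c_0b^{-8}$, which has a frame with $\|A\|_{L^3}\le b$ on an interval of length $2q$.

It is \emph{separated} if every $T$ with $\dist(T,q\Z)\ge1$ and $\De(T)\le\e b^{-2}$ satisfies both $\dist(T,\frac q2+q\Z)\le1$ and $\De(T)\ge b^{-3}$.
\end{definition}

Since $A\ge1$, a $b$-loop has $q\le b^3$.

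\subsection{Construction of a loop}

\begin{lemma}\label{first}
If the hypotheses of proposition~\ref{crowded} hold with $Z$ large, then there is a $b$-loop with $\sigma\le b^{-3}$ and $b\gs Z^{1/6}$.
\end{lemma}

\begin{proof}
Write $D=B^{-6}$ and let $m$ be the number of visits. Since $Z\cM B^{-3}\le m\le2\cM$ and $\cM\ge B^6$, we have $B^3\ge Z/2$ and $m\ge ZB^3$. Only $O(\cM B^{-3})=O(m/Z)$ visits have $A>B$. Group the others into consecutive blocks of $n+1$ visits, where $n=\lceil B^2\rceil$. For some block $t_0<\dots<t_n$ the interval $I=[t_0,t_n]$ satisfies
$$
q:=|I|\le\int_IA^3\ls\frac{n\cM}m\ls\frac{B^5}Z .
$$
Lemma~\ref{near} with $s\approx BD=B^{-5}$ gives, for all $k,l$,
$$
\|\dot\ga(\cdot+t_k-t_l)-\dot\ga\|_{L^3(I)}\ls s_0:=Z^{-1/3}B^{-10/3}.
$$
Modify $\dot\ga|_I$ by $O(D)$ on its last unit interval to get a $q$-periodic pseudo-orbit $w$, with error $O(D)$ supported there. Using the shifts $t_k-t_0$ and $t_k-t_n$ we get $\De(t_k-t_0)\ls s_0$. Note that $D\ls s_0$ and $s_0q^{2/3}\ls1/Z$.

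Lemmas~\ref{group}(a) and~\ref{aver} now give $j\in[n,q]$ and an average $\bar w$ of period $p=q/j$. Put $a^3=B^5/(Zj)$, so that $1\ls a\le BZ^{-1/3}$. Then
$$
d\approx\frac{j^{2/3}s_0}n\ls\frac1{Za^2B^2},\qquad
\|\bar e\|\ls\frac Dj+d^2\ls B^{-8}+Z^{-2}(aB)^{-4}.
$$

There is an interval $I'\subset I$ of length $np$ with $\int_{I'}A^3\ls na^3$ and $\int_{I'}|w-\bar w|^3\ls nd^3$. On it,
$$
\int_{I'}|K(\ga)-K(\bar w)|A^2\ls nda^2+Dn^{2/3}a^2\ls1 .
$$
By~\eqref{var}, $\bar w$ has a frame with norm $\ls A$ on $I'$. This has two consequences. First, this frame has $L^3$ norm $\ls a$ on some interval of length $2p$. Second, the monodromy of $\bar w$ satisfies $\|P^n\|\ls B^4$, so lemma~\ref{adapt}(b) applies with $\ell\approx B^{-2}\log B$.

The frame of lemma~\ref{adapt}(b) has its $L^3$ norm bounded by a constant times its $L^2$ norm. Take whichever of the two frames has the smaller $L^3$ norm $a_*$ over two periods. Then
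$$
1\le a_*\ls a,\qquad\sigma(\bar w)\ls a_*^{-2}B^{-2}\log B .
$$
Let $b=\max(a_*,\sqrt B)$. We have $b\ls BZ^{-1/6}$ and $b^2\ls aB$. Hence $b^8\|\bar e\|\ls Z^{-4/3}$ and $b^3\sigma(\bar w)\ls B^{-1/2}\log B$. Both are small when $Z$ is large.
\end{proof}

\subsection{Separation of the strands}

\begin{lemma}\label{reduce}
Let $b$ be large and let $w$ be a $b$-loop of period $q$ which is not separated. Then there is a $b$-loop $\tilde w$ of period at most $\frac23q$ with $\sigma(\tilde w)\le\sigma(w)+Cb^{-3}$.
\end{lemma}

\begin{proof}
Let $T$ violate the definition, and let $s=\max(\De(T),\de)\le\e b^{-2}$. Lemma~\ref{group}(b) gives $T'$ of order $j\ge2$, and
$$
\text{either}\quad j\ge3,\qquad\text{or}\quad j=2\ \text{ and }\ s\le b^{-3}.
$$
Put $p=q/j$ and $a=bj^{-1/3}\ge1$. By lemmas~\ref{group}(c) and~\ref{aver}, the $p$-periodic average $\bar w$ satisfies $\|w-\bar w\|_{L^3}\ls j^{2/3}s\le\e a^{-2}$ on every interval of length $2p$, and $\|\bar e\|\ls\e^2a^{-4}$.

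Shifting time, we may assume that the frame of $w$ has $L^3[0,2p]$ norm at most $a$. By~\eqref{var}, an adapted frame $\bar\Phi$ of $\bar w$, with $m=3$, has $L^3[0,2p]$ norm $a_1\ls a$.

Let $(\tau_i,y_i)$ be the coordinates of $w(\cdot+ip)$ relative to $\bar w$, and let $x_i=\bar\Phi(0)^{-1}y_i(0)$. This sequence has period $j$. Variation of constants in~\eqref{ode} gives, with norms on $[0,2p]$,
$$
a_1|x_i|\ls\|y_i\|_{L^3}+a_1^2\big(\|y_i\|_{L^3}^2+\de+\|\bar e\|\big)\ls\e a^{-2},
\qquad\text{so}\qquad|x_i|\ls\e a_1^{-3}.
$$
Let $F$ be the return map of the geodesic flow, along $\bar w$, to the disc $E(\bar w(0),\cdot)$, written in the coordinate $x=\bar\Phi(0)^{-1}y$. By lemma~\ref{near} and~\eqref{ode}, it is defined for $|x|\le\sqrt\e\,a_1^{-3}$, and
\begin{equation}\label{ret}
DF=P\big(\mathrm{Id}+O(\sqrt\e)\big),\qquad x_{i+1}=F\big(x_i+O(a_1\de)\big).
\end{equation}
Here $P$ is, up to sign, the matrix of lemma~\ref{adapt}(a).

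\smallskip
\noindent\emph{Case 1: $|x_{i+k}-x_i|\le a_1\de/\e$ for some $i$ and some $k\in\{1,2\}$ with $k<j$.}

Let $\tau=\tau_i(0)-\tau_{i+k}(0)=O(\e)$. Then $|w(ip+kp+\tau)-w(ip)|\ls a^2\de/\e$. Lemma~\ref{near}, applied along $w$, gives
$$
\De(kp+\tau)\ls s_1:=a^2b^2\de/\e .
$$
For $l\le j$ we have $\De(l\tau)\le\De(lkp)+l\De(kp+\tau)\ls j(s+s_1)\ls\e q^{1/3}$. By~\eqref{short} and induction on $l$, all the numbers $l\tau$ are $O(\e)$. Since $j(kp+\tau)\equiv j\tau$, \eqref{short} now gives $|\tau|q^{1/3}\ls s_1$. Therefore $\De(kp)\ls s_1$.

Let $\tilde w$ be the average of $w$ over the subgroup generated by $kp$, whose order is between $2$ and $j$. By lemma~\ref{group}(c) we can take $d\approx j^{2/3}s_1=c_0\e^{-1}b^{-4}$. So
$$
\|\tilde e\|\le\tfrac{11}{10}2^{-2/3}\de+Cc_0\e^{-2}\de\le\de
$$
if $c_0$ is small. By~\eqref{var}, $\tilde w$ has a frame whose $L^3$ norm on two consecutive periods is at most $2^{-1/3}b\,(1+O(b^{-2}))\le b$. Finally $|w-\tilde w|\ls b^{-4}$ by~\eqref{sup}, which bounds $\sigma(\tilde w)$.

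\smallskip
\noindent\emph{Case 2: all those differences exceed $a_1\de/\e$.}

By~\eqref{ret}, the vectors $v_i=x_{i+1}-x_i$ satisfy $v_{i+1}=P(v_i+O(\sqrt\e\,|v_i|))$. Hence
$$
v_{i+1}+v_{i-1}=(\tr P)\,v_i+O\big(\sqrt\e\,\|P\|\,|v_i|\big).
$$
Choose $i$ with $|v_i|$ maximal. Since $\|P\|\ls1+|\tr P|$, we get $|\tr P|\le2+O(\sqrt\e)$ and $\|P\|\ls1$.

A matrix with determinant $1$ and trace in $[-2,2]$ has conjugates arbitrarily close to a rotation. By compactness, for small $\e$ there is a euclidean norm in which $DF$ is everywhere $10^{-9}$-close to one rotation $R_\vt$. This norm is equivalent to the given one, with constants independent of $\e$. The points $x_i$ lie in a disc smaller than the domain of $F$ by a factor $O(\sqrt\e)$.

If $|\vt|\le10^{-3}$, apply lemma~\ref{poly} to $F$ and $(x_i)$. If $|\vt-\pi|\le10^{-3}$ and $j\ge3$, apply it to $F^2$ and $(x_{2i})$. In both cases we get a non-hyperbolic closed geodesic, contrary to our assumption.

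Otherwise the contraction $x\mapsto(\mathrm{Id}-R_\vt)^{-1}(F(x)-R_\vt x)$ gives a fixed point $x_*$ of $F$, with $|x_*|\ls|F(0)|\ls a_1\|\bar e\|$. It is elliptic unless $|\vt-\pi|\le10^{-3}$. So we must have $j=2$ and $s\le b^{-3}$.

Then $\|w-\bar w\|_{L^3[0,2p]}\ls b^{-3}$, $\|\bar e\|\ls b^{-6}$ and $|x_*|\ls b^{-5}$. Let $\tilde w$ be the periodic orbit of $x_*$; its error is zero. By lemma~\ref{near} and~\eqref{sup}, its period is $p+O(b^{-5})$, and on $[0,2p]$ it is $O(b^{-3})$-close to $w$, both in $L^3$ and uniformly. By~\eqref{var} it has a frame with $L^3$ norm at most $2^{-1/3}b\,(1+O(b^{-1}))\le b$ on two periods. Rescaling time by $1+O(b^{-5})$ to match the periods, we get $\sigma(\tilde w)\le\sigma(w)+Cb^{-3}$.
\end{proof}

\subsection{Closing a separated loop}

\begin{lemma}\label{close}
Let $b$ be large and let $w$ be a separated $b$-loop with $\sigma\ls b^{-3}\log b$. Then $e^{2\psi}g$ has an elliptic closed geodesic for some smooth $\psi$ with $\|\psi\|_{C^{2,\alpha}}\ls b^{5\alpha-3}\log^4b$.
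\end{lemma}

\begin{proof}
Assume that $\|A\|_{L^3[0,q]}\le b$, and let $t\in[0,q]$. Suppose that $\dist(t'-t,q\Z)\ge1$ and $|w(t')-w(t)|\le c\,b^{-3}/A(t)$. Lemma~\ref{near} gives $\De(t'-t)\ls bA(t)|w(t')-w(t)|+b^2\de$. Since $w$ is separated,
\begin{equation}\label{sep}
\dist(t'-t,\tfrac q2+q\Z)\le1\qquad\text{and}\qquad|w(t')-w(t)|\gs b^{-5}.
\end{equation}
Moreover $|\iota w(t')-w(t)|\ge c\,b^{-3}/A(t)$ for every $t'$. Otherwise, by lemma~\ref{near}, the pseudo-orbit $\iota w(t+t'-\cdot)$ would be close to $w$ at all times. This is absurd at time $(t+t')/2$.

Let $N=\lceil q\rceil$ and $t_i=iq/N$. Let $\beta_i$ be the geodesic arc of length $q/N$ with initial vector $w(t_i)$. Its tangent stays within $O(\de)$ of $w$. Fix $i$ and consider the indices $k$ at cyclic distance at least $5$ from $i$. By the above, $\angle(\beta_i,\beta_k)\gs b^{-5}$. We claim that
\begin{equation}\label{sum}
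\sum\nolimits_k\angle(\beta_i,\beta_k)^{-1}\ls b^5\log b .
\end{equation}
The terms with $\angle\ge c$ contribute $O(b^3)$. For each other $k$ there is a time $t_k'=t_k+O(1)$, which we reduce modulo $q$, at which $w$ or $\iota w$ crosses the disc $E(w(t_i),\cdot)$ within distance $O(\angle(\beta_i,\beta_k))$ of its center.

Sort these $k$ by orientation and by the dyadic size $a$ of $A(t_k')$. A class has $O(b^3/a^3)$ elements. By~\eqref{sep}, a disc of radius $c/(ab^3)$ contains $O(1)$ of its crossings. So its $m$-th nearest crossing is at distance $\gs\sqrt m/(ab^3)$ once $m\ge C$. Thus the class contributes $\ls b^5+ab^3(b^3/a^3)^{1/2}\ls b^5$. This proves~\eqref{sum}.

Let $r=b^{-5}/\log^2b$. By~\eqref{sum} and lemma~\ref{cross}, the times at which $\beta_i$ is within $10r$ of these arcs are covered by $O(b^3)$ intervals of total length $O(1/\log b)$. Choose a smooth function $0\le\chi_i\le1$ which vanishes on these intervals and within $1/100$ of the ends of $\beta_i$. We can arrange that $\chi_i=1$ on a set of measure at least $1/4$, and that $|\chi_i^{(m)}|\ls r^{-m}$ for $m\le3$.

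Let $\zeta$ be a fixed bump function supported in $[-1,1]$ and equal to $1$ near $0$. In Fermi coordinates $(t,y)$ along $\beta_i$ put
$$
\psi_i=\chi_i(t)\,\zeta(y/r)\Big[z_i(t)\big(y-h_i(t)\big)-\tfrac\nu2\big(y-h_i(t)\big)^2\Big],
$$
where $z_i$ is a solution of the Jacobi equation along $\beta_i$. (Conformal factors of this kind are used in~\cite{Ri}.) The condition that the graph of $h_i$ be a geodesic of $e^{2\psi_i}g$ is an ordinary differential equation which does not involve $\nu$:
$$
h_i''+Kh_i=\chi_iz_i+O(h_i^2+h_i'^2).
$$
Solve it with $h_i(0)=h_i'(0)=0$. The derivative of the final data with respect to $z_i$ is given by the form $\int\chi_iz^2$, which is uniformly positive. By the inverse function theorem, there is $z_i=O(\de)$ for which the graph joins $\beta_{i+1}$ smoothly.

Let $\psi=\sum\psi_i$. The supports of the $\psi_i$ are disjoint, and each meets only its own graph. So for every $\nu$ the graphs form one and the same closed geodesic of $e^{2\psi}g$. Along it $\psi=0$, and the curvature is $K-\De_g\psi=K(w)+\nu\chi_i+O(\de)$. Its $i$-th arc has length $q/N+O(\de)$.

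Let $\la=\sigma+b^{-3}$ and $\nu_0=C\la$, with $C$ large. On each arc, the perturbation with $\nu=\pm\nu_0$ turns every direction further than the addition of $\pm\la$ to $K(w)$ does. Since $\rot(K-\la)<\rot(K+\la)$, the rotation numbers for $\nu=\pm\nu_0$ differ. By (R), the geodesic is elliptic for some $|\nu|\le\nu_0$.

Finally, $\|\psi\|_{C^m}\ls(\de/r+\nu_0)\,r^{2-m}$ for $m=2,3$. Interpolation gives the stated bound.
\end{proof}

\begin{proof}[Proof of proposition~\ref{crowded}]
Start with the loop of lemma~\ref{first}. Periods of $b$-loops lie in $[1,b^3]$, so lemma~\ref{reduce} can be applied only $O(\log b)$ times. We reach a separated $b$-loop with $\sigma\ls b^{-3}\log b$. Apply lemma~\ref{close}, noting that $5\alpha<3$ and that $b\to\infty$ as $Z\to\infty$.
\end{proof}

\section{Sparse closed geodesics.}\label{s3}

Let $\ga$ be a hyperbolic closed geodesic. Let $U=(u,u')$ and $S=(s,s')$ be unstable and stable solutions of its Jacobi equation, with $\det(U,S)=1$. In analogy with Muckenhoupt's constant for Hardy's inequality, define
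$$
\cM=\cM(\ga)=\max_t\Big(\int_{-\infty}^t|U|^3\cdot\int_t^{\infty}|S|^3\Big)^{1/2}.
$$
The function being maximized is periodic. Shift time and rescale $U$ and $S$ so that both integrals equal $\cM$ at $t=0$. In this section put
$$
h(t)^3=\frac1\cM\int_{-\infty}^t|U|^3,\qquad\Psi=(U/h,\,hS),\qquad A=\|\Psi\|,
$$
and let $I_n=\{t\;|\;2^n\le h(t)\le2^{n+1}\}$ for $n\in\Z$.

The function $A$ is periodic. We have $0<h'/h\ls1$, so $|I_n|\gs1$ and $A$ changes by a bounded factor in unit time. On $I_n$ the frame $(2^{-n}U,2^nS)$ has norm $\approx A$. By the definition of $\cM$,
\begin{equation}\label{mass}
\int_{I_n}A^3\ls\cM,\qquad\int_{I_{-1}}|U|^3=\tfrac78\cM,\qquad\int_{I_0}|S|^3\ge\tfrac78\cM .
\end{equation}
In particular $A\ls\cM^{1/3}$, and $h$ doubles in time $O(\cM)$. So \emph{an upper bound for $\cM$ gives uniform constants of hyperbolicity}, including a lower bound for the angle between $U$ and $S$.

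\begin{definition}
The geodesic $\ga$ is \emph{$(\theta,Z)$-sparse} if during each $I_n$ it makes at most $ZD^\theta\cM$ visits to any ball of radius $D\ge1/\cM$.
\end{definition}

By~\eqref{mass}, every hyperbolic closed geodesic is $(0,C)$-sparse.

\begin{proposition}\label{sparse}
Let $\theta\in\{0,\frac12\}$, $\kappa=2-\frac23\theta$ and $\alpha<1/\kappa$. Given $Z$ and $\e_*>0$, there is $\cM_0$ with the following property. If $\ga$ is $(\theta,Z)$-sparse and $\cM\ge\cM_0$, then there is a smooth $\psi$ with $\|\psi\|_{C^{2,\alpha}}<\e_*$ such that $e^{2\psi}g$ has an elliptic closed geodesic which is $\e_*$-close in the $C^1$ sense to an iterate of $\ga$.
\end{proposition}

From now on constants may depend on $Z$ and $\alpha$. We replace $\ga$ by a high even iterate, of period $\ell$. This changes neither $\cM$ nor sparseness, and it makes $\Psi$ and the normal vector periodic.

Write $\|f\|_*=\sup_n\int_{I_n}|f|$. The operator
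$$
Gf(t)=s(t)\int_{-\infty}^tuf+u(t)\int_t^\infty sf
$$
inverts $\frac{d^2}{dt^2}+K$ on bounded functions and preserves periodicity. Summing a geometric series gives
\begin{equation}\label{green}
|Gf|+|(Gf)'|\ls A\,\|Af\|_* .
\end{equation}

\subsection{Changing the rotation number}
Let $\cJ$ be the set of integers $i$ such that $[i,i+1]$ meets $I_{-1}\cup I_0$, and let $J$ be the union of these unit intervals. Write $A_i=A(i)$. For $a=1,2,4,\dots$ let
$$
\cJ_a=\{i\in\cJ\;|\;a\le A_i<2a\},\qquad W_a=a/\cM .
$$
We only consider those $a$ with $\cJ_a\ne\emptyset$. Then $\#\cJ_a\ls\cM/a^3$ and $\cM^{-1}\le W_a\ls\cM^{-2/3}$. Let $k_0=\Lambda W_a$ on $[i,i+1)$ for $i\in\cJ_a$, and $k_0=0$ outside $J$.

\begin{lemma}\label{turn}
There are uniform constants $\Lambda,\e_1>0$ and a sign $\varsigma$ with the following property. Let the function $k\ge k_0$ and the traceless matrix $E$ be $\ell$-periodic, with $\|A^2E\|_*\le\e_1$. Replace $K$ by $K+\varsigma k$ in $L$ and add $E$. Then the resulting system has rotation number different from $\rot(K)$.
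\end{lemma}

\begin{proof}
We use the Birman--Schwinger principle. Since $k_0\approx\Lambda A/\cM$ on $J$, \eqref{mass} gives
$$
\int_{t<0}k_0u^2\gs\Lambda,\qquad\int_{t>0}k_0s^2\gs\Lambda,\qquad\int k_0A^2\ls\Lambda .
$$
Test the compact self-adjoint operator $\sqrt{k_0}\,G\sqrt{k_0}$ on $\sqrt{k_0}\,u1_{t<0}$ and $\sqrt{k_0}\,s1_{t>0}$. This shows that its norm is $\gs\Lambda$. Fix $\Lambda$ so that it has an eigenvalue $-1/\mu$ with $|\mu|\le\frac12$. Then $y''+(K+\mu k_0)y=0$ has a non-zero solution which is proportional to $u$ before $J$ and to $s$ after $J$. Let $\varsigma$ be the sign of $\mu$.

For a solution $Y$ of the system in the statement, the angle $\vt=-\varsigma\arg(\Psi^{-1}Y)$ satisfies
$$
\vt'=-\frac{h'}h\sin2\vt+k\,y_\vt^2+O(A^2|E|),\qquad
y_\vt=\frac uh\cos\vt-\varsigma hs\sin\vt .
$$
First take $E=0$ and $k=\la k_0$ with $\frac12\le\la\le1$, and start with $\vt=0$ at the beginning of $J$. By comparison with $\la=|\mu|$, the angle at the end of $J$ is at least $\pi/2$. Since the first term is negative on $(0,\pi/2)$, this forces $\int k_0y_\vt^2\ge\pi/2$. As $\int_J(h'/h+k_0A^2)\ls1$, the variational equation shows that the final angle has derivative $\gs1$ with respect to $\la$. So for $\la=1$ it is at least $\pi/2+c$.

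When $k=0$ and $E=0$, the angles $0$ and $\pi$ attract at the rate $h'/h$. By comparison and Gronwall's inequality, there are $c_1,\e_1>0$ such that the system in the statement has the following two properties.
\begin{itemize}
\item If $\vt\ge-c_1$ at the beginning of $J$, then $\vt\ge\pi-c_1$ after $h$ has doubled a bounded number of times.
\item If $\vt\ge\pi-c_1$ at some time, then the same holds when $h$ has grown by any factor in $[2,4]$.
\end{itemize}
Since $\ga$ is a high iterate, the period map sends $-c_1$ to at least $\pi-c_1$. So $\vt$ gains on average at least $\pi$ per period. For the Jacobi equation itself, $\vt\equiv0$ is a solution.
\end{proof}

\subsection{A perturbation which follows the geodesic}
Fix $\eta>0$ with $\alpha(\kappa+3\eta)<1$, and let $R=\cM^{-1-\eta}$. Let $\cK$ be the set of $\ell$-periodic $C^{1,1}$ functions $y$ such that
$$
|(y,y')|\le RA,\qquad|y''+Ky|\le1/\cM .
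$$
It is convex, and compact in the $C^1$ topology.

For $y\in\cK$ let $\ga^y$ be the graph of $y$ in Fermi coordinates along $\ga$. In these coordinates the geodesic equation is $y''+Ky=O(y^2+y'^2)$, and $R^2A^2\ls\cM^{-4/3}$. So $\ga^y|_{[i,i+1]}$ is $O(1/\cM)$-close in the $C^1$ sense to a geodesic arc $\beta_i$. This arc is $O(A_i/\cM)$-close to $\ga|_{[i,i+1]}$.

For each $a$ write $W=W_a$ and $\rho=W^{\kappa+3\eta}$. Let $\Gamma_a$ be the union of the arcs $\ga^y([i,i+1])$ with $i\in\cJ_a$. Let $k_a\in C^\infty(M)$ be a mollification, at scale $\rho/10$, of the function
$$
\Lambda W\min\big\{1,\,(2-\dist(\cdot,\Gamma_a)/\rho)_+\big\}.
$$
Then $k_a\ge0$, $k_a=\Lambda W$ on $\Gamma_a$, and $\|k_a\|_{C^\alpha}\ls W\rho^{-\alpha}$. Define
$$
(-\De_g+W^{-2})\,\psi_a=k_a,\qquad\psi^y=\sum\nolimits_a\psi_a .
$$
The map $y\mapsto\psi^y$ is continuous from $\cK$ to $C^\infty(M)$.

\begin{lemma}\label{force}
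Uniformly in $y\in\cK$, we have $|\nabla\psi^y|\ls\cM^{-4/3}$, and $\|\psi^y\|_{C^{2,\alpha}}\to0$ as $\cM\to\infty$. Along $\ga^y$,
$$
\|A\,\nabla\psi^y\|_*\ls\cM^{-1-2\eta}\log\cM,\qquad
\sum\nolimits_a\|A^2W_a^{-2}\psi_a\|_*\ls\cM^{-2\eta}\log\cM .
$$
\end{lemma}

\begin{proof}
The Green function $\mathcal G$ of $-\De_g+W^{-2}$ is positive. The Gaussian bounds for the heat kernel give $W^{-1}\mathcal G+|\nabla\mathcal G|\ls d^{-1}e^{-cd/W}$ at distance $d$. Thus
$$
F_a:=W^{-1}\psi_a+|\nabla\psi_a|\ls W^2 .
$$
By Schauder's estimate, $\|\psi_a\|_{C^{2,\alpha}}\ls W\rho^{-\alpha}+W^{1-\alpha}$, and both terms are positive powers of $W$. Summing over $a$ gives the first two assertions.

Integrating the kernel over the $3\rho$-neighbourhood of each arc of $\Gamma_a$ gives the finer bound
$$
F_a(x)\ls W\rho\log\cM\sum_{i\in\cJ_a}e^{-c\dist(x,\beta_i)/W}.
$$
By lemma~\ref{cross},
$$
\int_j^{j+1}F_a(\ga^y)\,dt\ls W\rho\log\cM\sum_{i\in\cJ_a}\omega_{ij},
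\qquad\omega_{ij}=\frac W{W+\angle(\beta_i,\beta_j)} .
$$

Fix $n$, and let $j$ run over the integers such that $[j,j+1]$ meets $I_n$. Fix any $i$ and let $D\ge W$. If $A_j\le2a$ and $\angle(\beta_i,\beta_j)\le D$, then at some time $j+O(1)$ the vector $\dot\ga$ is within $O(D)$ of the initial vector of $\beta_i$ or of its flip. By sparseness there are $O(D^\theta\cM)$ such $j$. By~\eqref{mass} and H\"older's inequality, the sum of their $A_j$ is $O(D^{2-\kappa}\cM)$. Summing over dyadic $D\ge W$,
\begin{equation}\label{row}
\sum_{j:\,A_j\le2a}A_j\,\omega_{ij}\ls W^{2-\kappa}\cM .
\end{equation}
Exchanging the roles of the indices, $\sum_{i\in\cJ_a}\omega_{ij}\ls W^{2-\kappa}\cM/a$ for every $j$.

Let $m\in\{1,2\}$. For the terms with $A_j\le2a$ use~\eqref{row} and $\#\cJ_a\ls\cM/a^3$. For the others use the exchanged bound and $\sum_{A_j>2a}A_j^m\ls a^{m-3}\cM$. Together these give
$$
\sum_j\sum_{i\in\cJ_a}A_j^m\,\omega_{ij}\ls a^{m-4}\,W^{2-\kappa}\cM^2 .
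$$
Since $W=a/\cM$, we get $\|A^mF_a\|_*\ls a^{m-1}\cM^{-1}W^{3\eta}\log\cM$. The remaining assertions follow, because $\sum_aW_a^{3\eta}\ls\cM^{-2\eta}$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{sparse}]
Let $\la\in[0,1]$ and $y\in\cK$. Up to parametrization, $\ga^y$ is a geodesic of $e^{2\varsigma\la\psi^y}g$ exactly when
$$
y''+Ky=\cN(\la,y),
$$
where $\cN$ is continuous in $(\la,y)$ and $|\cN|\ls y^2+y'^2+\la|\nabla\psi^y(\ga^y)|$. By lemma~\ref{force} and~\eqref{mass},
$$
|\cN|\ls\cM^{-4/3},\qquad\|A\cN\|_*\ls R^2\cM+\cM^{-1-2\eta}\log\cM=o(R).
$$
By~\eqref{green}, for large $\cM$ the continuous map $(\la,y)\mapsto G\cN(\la,y)$ sends $[0,1]\times\cK$ into $\cK$.

Browder's theorem~\cite{Br} says that such a family of self-maps of a compact convex set has a connected set of fixed points $(\la,y)$ meeting both $\la=0$ and $\la=1$. Each fixed point is a closed geodesic of the corresponding metric. At $\la=0$, the number $R'=\sup|(y,y')|/A\le R$ satisfies $R'\ls R'^2\cM$. So $y=0$ there.

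Consider a fixed point with $\la=1$. The curvature of the new metric is
$$
e^{-2\varsigma\psi^y}\Big(K+\varsigma\sum\nolimits_a\big(k_a-W_a^{-2}\psi_a\big)\Big),
$$
and the speed of $\ga^y$ is $1+O(RA+\psi^y)$. So its Jacobi equation, written with the parameter $t$, has the form of lemma~\ref{turn} with
$$
k=\sum\nolimits_ak_a(\ga^y)\ge k_0,\qquad|E|\ls RA+\sum\nolimits_aW_a^{-2}\psi_a(\ga^y).
$$
By lemma~\ref{force} and~\eqref{mass}, $\|A^2E\|_*\ls\cM^{-\eta}$. Hence the rotation number differs from the one at $\la=0$. By (R), one of the closed geodesics in the connected set is elliptic. Lemma~\ref{force} bounds the perturbation, and $|(y,y')|\ls\cM^{-2/3}$.
\end{proof}

\section{Proof of theorems A and B.}\label{s4}

A metric is \emph{bumpy} if no closed geodesic has a root of unity as an eigenvalue. It is \emph{Kupka-Smale} if, in addition, the invariant manifolds of its hyperbolic closed geodesics meet transversally. We use the following results on closed connected surfaces.

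\begin{theorem}[Contreras, Paternain~\cite{CP}]\label{KS}
The Kupka-Smale metrics are dense in the $C^\infty$ topology.
\end{theorem}

\begin{theorem}[Contreras, Mazzucchelli~{\cite[theorem D]{CM}}]\label{ano}
If the closure of the set of periodic orbits of a Kupka-Smale geodesic flow is uniformly hyperbolic, then the flow is Anosov.
\end{theorem}

\begin{theorem}[Liu, Ures~{\cite[theorem B]{LU}}]\label{dense}
A $C^\infty$ generic metric is bumpy, and its periodic vectors are dense in the unit tangent bundle.
\end{theorem}

\noindent{\bf Proof of theorem A:}

Suppose that no smooth metric in some $C^{2,\alpha}$ neighbourhood of $g$ has an elliptic closed geodesic. We show that $g$ is Anosov.

By theorem~\ref{KS}, take Kupka-Smale metrics $g_n\to g$ in the $C^\infty$ topology. After discarding finitely many of them, there is $\e_*>0$ such that $e^{2\psi}g_n$ has no elliptic closed geodesic whenever $\|\psi\|_{C^{2,\alpha}}<\e_*$. In particular all closed geodesics of $g_n$ are hyperbolic. Let $\ga$ be one of them, and let $Z$ be a large constant, independent of $n$ and $\ga$.

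\smallskip
\noindent{\bf The crowded case.}
Suppose that $\ga$ is not $(\frac12,Z)$-sparse. By~\eqref{mass}, proposition~\ref{crowded} applies to one of the intervals of \S\ref{s3}, with $C\cM(\ga)$ in place of $\cM$. This contradicts the choice of $\e_*$.

\smallskip
\noindent{\bf The sparse case.}
So $\ga$ is $(\frac12,Z)$-sparse. For $\theta=\frac12$ we have $1/\kappa=3/5$. Proposition~\ref{sparse} then shows that $\cM(\ga)<\cM_0$.

\smallskip
Thus all closed geodesics of all the $g_n$ are hyperbolic with the same constants. The exponential estimates for the stable and unstable solutions, and the bound for their angle, pass to limits. So the closure of the periodic orbits of $g_n$ is uniformly hyperbolic, and $g_n$ is Anosov by theorem~\ref{ano}.

The periodic orbits of a volume preserving Anosov flow are dense. Hence the same constants hold on the whole unit tangent bundle of $g_n$. Letting $n\to\infty$, we conclude that $g$ is Anosov.
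\qed

\medskip
\noindent{\bf Proof of theorem B:}

Suppose that the conclusion fails for $g$ and an open set of directions $O$. Choose a non-empty open set $O'$ with closure in $O$, and metrics $g_n\to g$ as in theorem~\ref{dense}. For large $n$, the closed geodesics of $g_n$ tangent to $O'$ are hyperbolic. They are $(0,C)$-sparse, and $1/\kappa=1/2$ for $\theta=0$. So proposition~\ref{sparse} bounds their $\cM$ uniformly. The closure of the union of their orbits is therefore a hyperbolic set, with constants independent of $n$. Its interior $\Omega$ contains $O'$.

The strong stable and unstable manifolds of a recurrent point of $\Omega$ lie in $\Omega$, because $\Omega$ is open and invariant. Recurrent points are dense. By continuity, $\overline\Omega$ contains the local stable and unstable manifolds of each of its points. So $\overline\Omega$ is open, and it is the whole unit tangent bundle. Hence the $g_n$ are Anosov with uniform constants, and so is $g$.
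\qed

\end{document}
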